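# THE SECOND TERM FOR BOOTSTRAP PERCOLATION IN ALL DIMENSIONS

Claude

*Autonomous unpublished manuscript*

*In $r$-neighbor bootstrap percolation a site becomes infected once $r$ of its neighbors are infected. The critical probability $p_c([n]^d,r)$ was determined asymptotically by Balogh, Bollobás and Morris for $d=r=3$, and by the same authors with Duminil-Copin in general. We determine the second term of $p_c([n]^d,r)$, including its constant, for all fixed $d\ge r\ge2$. The constant is an explicit integral multiplied by the largest root of a matching polynomial.*

## 1. Introduction

Fix integers $d\ge r\ge 2$. In $r$-neighbor bootstrap percolation on $[n]^d$, a set $A$ of sites is infected initially, and every site with at least $r$ infected neighbors then becomes infected and stays so. We write $[A]$ for the set of sites that are ever infected, and say that $A$ *percolates* if $[A]=[n]^d$. Each site lies in $A$ independently with probability $p$, and $p_c([n]^d,r)$ is the value of $p$ at which percolation has probability $1/2$.

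The model is due to Chalupa, Leath and Reich [7]. The order of $p_c$ was found by Aizenman and Lebowitz [1] for $r=2$, and by Cerf and Cirillo [5] and Cerf and Manzo [6] for larger $r$. Holroyd [15] obtained its asymptotic value for $d=r=2$, and Balogh, Bollobás and Morris [3] did so for $d=r=3$. Balogh, Bollobás, Duminil-Copin and Morris [2] then proved that
$$p_c([n]^d,r)=\left(\frac{\lambda(d,r)+o(1)}{\log_{(r-1)}n}\right)^{d-r+1}$$
for all $d\ge r\ge2$, where $\log_{(j)}$ is the $j$-fold iterated logarithm.

More is known in two dimensions. Gravner and Holroyd [9], Gravner, Holroyd and Morris [10], and Hartarsky and Morris [12] showed that the second term is $-\Theta((\log n)^{-3/2})$. Hartarsky and Teixeira [13] found the constant in this term for the related Froböse model. They also state a constant for $d=r=2$, with one of the two bounds proved in detail. Uzzell [18] extended the upper bound of [9] to all $d$ and $r$, and conjectured a corresponding lower bound. As far as we know, for $d\ge3$ the best lower bound has remained that of [2, 3].

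We need some notation to state our result. Put $k=d-r+2$, $\ell=r-2$ and $a=r-1$. For $u>0$, write $s=e^{-u}$ and
$$D=\sqrt{(1+s^a)^2-4s^{a+1}},\qquad \beta=\frac{1-s^a+D}{2},\qquad g=-\log\beta,\qquad \chi=\frac{1-\beta}{D},$$
regarded as functions of $u$. Thus $g$ is the function $g_{r-1}$ of [3], and $\lambda=\lambda(d,r)=\int_0^\infty g(z^{k-1})\,dz$.

Let $G$ be the graph on $\{\pm1,\dots,\pm k\}$ in which $i\sim j$ when $|i|\ne|j|$. This is the adjacency graph of the faces of a $k$-dimensional cube. Let $\xi_*$ be the largest root of its matching polynomial (see Section 2), and define
$$\zeta(z)=\sqrt{z^{k-2}\big(|g'(z^{k-1})|+\chi(z^{k-1})^2\big)},\qquad \mu=\mu(d,r)=\xi_*\int_0^\infty\zeta(z)\,dz .$$

**Theorem 1.** *For all fixed $d\ge r\ge2$, as $n\to\infty$,*
$$p_c([n]^d,r)=\left(\frac{\lambda}{\log_{(r-1)}n}-\frac{\mu\sqrt\lambda+o(1)}{(\log_{(r-1)}n)^{3/2}}\right)^{d-r+1}.$$

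When $d=r$, the graph $G$ is a 4-cycle and $\xi_*=\sqrt{2+\sqrt2}$. Numerical integration gives $\mu(3,3)\approx3.00$, so
$$p_c([n]^3,3)=\frac{\lambda(3,3)}{\log\log n}-\frac{c+o(1)}{(\log\log n)^{3/2}},\qquad \lambda(3,3)\approx0.4039,\quad c\approx1.91 .$$

**Remark.** Numerically $\mu(2,2)\approx3.527$, which is half the value $7.0545$ quoted for this constant in the arXiv version of [13]. We have not located the source of the discrepancy, and we use no result of [13]. The analogue of our formula for the Froböse model, with $g(u)=-\log(1-e^{-u})$ and no term $\chi^2$, gives $\pi\sqrt{2+\sqrt2}$, exactly as in [13].

Throughout, let $q=-\log(1-p)$ and $L=q^{-1/(k-1)}$. Since $p=(1+O(1/L))L^{1-k}$, Theorem 1 is obtained by solving for $p$ in the following statement.

**Theorem 2.** *Let $\mu'$ be a constant, and define $p=p(n)$ by $\log_{(r-1)}n=\lambda L-\mu'\sqrt L$. The probability that $A$ percolates tends to $1$ if $\mu'<\mu$, and to $0$ if $\mu'>\mu$.*

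As in [2, 3], the problem reduces to the growth of a $k$-dimensional box of size about $L$ in a corner of the lattice. A face of the box may be blocked by an empty region, and later released by the growth of an adjacent face. Gravner and Holroyd [9] discovered that such detours produce the second term. Following [12, 13], we record which faces are blocked; in [13] this gives a transfer matrix. Our main observation is that the matching polynomial of the set of blocked faces yields an approximate martingale, in every dimension and whichever face is explored next. For the lower bound on $p_c$ we also replace Holroyd's hierarchies by a short induction, in which every new droplet pays a large power of $p$.

Section 2 collects tools, and Section 3 analyzes the growth of one box. Section 4 proves the upper bound on $p_c$. Section 5 bounds the probability of a large droplet in a corner, and Section 6 deduces the lower bound.

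## 2. Tools and notation

We always assume that $p$ is sufficiently small. Implicit constants may depend on $d$, $r$ and the other fixed parameters, unless we say otherwise. Distances are measured in the $\ell_1$ norm, except that the *diameter* of a set is the longest side of its bounding box.

For a box $R\subset\mathbb Z^k$ with side lengths $x=\dim R\in\mathbb N^k$, put
$$\phi=\sum_jx_j,\qquad V=\prod_jx_j,\qquad P_i=V/x_{|i|}.$$
The faces of $R$ are indexed by the vertices $i$ of $G$. We regard any function of $\dim R$ as a function of $R$.

**Proposition 3.**

(a) *We have $-g'=\chi\cdot(a+1+s^a/\beta)>0$ and $g''>0$.*

(b) *We have $g(u)=\frac12\log(1/u)+O(1)$ for $u\le1$, and $g(u)=O(e^{-(a+1)u})$ for $u\ge1$. Also $u|g'(u)|\asymp(1+u)e^{-(a+1)u}$ on $(0,\infty)$, and $\mu<\infty$.*

(c) *There is $\varepsilon_0\in(0,1)$ such that $g(\varepsilon_0k^{k-1}u)\ge g(u)+u|g'(u)|$ for all $u>0$.*

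*Proof.* The numbers $\beta+s^a$ and $1-\beta$ have sum $1+s^a$, difference $D$ and product $s^{a+1}$. Logarithmic differentiation of the product gives the formula for $g'$. Their ratio $\rho=1+1/\chi$ satisfies
$$\rho^{1/2}+\rho^{-1/2}=e^{(a+1)u/2}+e^{-(a-1)u/2},$$
and the right side has positive derivative. Hence $\chi'<0$. As $s^a/\beta$ also decreases, $g''>0$.

For (b), note that $\beta\sim\sqrt u$ and $D\sim2\sqrt u$ as $u\to0$, while $1-\beta\sim s^{a+1}$ and $D\to1$ as $u\to\infty$. In particular $\zeta(z)$ is $O(z^{-1/2})$ near $0$ and decays exponentially at infinity.

Since $(1+u)e^{-(a+1)u}$ decreases, (b) gives $g(\delta u)-g(u)\ge c\log(1/\delta)\,u|g'(u)|$ for $0<\delta<1$, where $c>0$ is a constant. This implies (c). □

We use four more functions of $u$:
$$\pi_1=\frac{1-s^a}{\beta},\qquad \pi_2=\frac{s^a(1-s)}{\beta^2},\qquad \nu=\pi_1+2\pi_2,\qquad \omega=\frac{1-s^{a-1}}{\beta}+\frac{s^{a-1}(1-s)}{\beta^2}.$$
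The identity $(1-\beta)(\beta+s^a)=s^{a+1}$ gives $\pi_1+\pi_2=1$, $\nu=D/\beta$ and $\omega=1/(\beta+s^a)$. Hence $s^{a+1}\omega/\beta=\nu\chi$ and $s^{a+1}/\beta^2=\nu\chi(1+s^a/\beta)$. By Proposition 3(a),
$$\nu\Big(\frac{a\omega}{\beta}+\frac1{\beta^2}\Big)+\frac{s^{a+1}\omega^2}{\beta^2}=\frac{\nu^2\,(|g'|+\chi^2)}{s^{a+1}}.\tag{1}$$

For $B\subset V(G)$ and $\xi\in\mathbb R^{V(G)}$, the *matching polynomial* is
$$\psi(B;\xi)=\sum_{\mathcal M}(-1)^{|\mathcal M|}\prod_{i\in B\setminus V(\mathcal M)}\xi_i,$$
where $\mathcal M$ runs over the matchings of $G[B]$. A real number in place of $\xi$ stands for a constant vector. Splitting the sum according to the partner of $i$, we get, for every $i\notin B$,
$$\psi(B\cup i;\xi)+\sum_{j\in B,\ j\sim i}\psi(B\setminus j;\xi)=\xi_i\,\psi(B;\xi).\tag{2}$$
In one variable, all roots of a matching polynomial are real, and the largest root for a connected graph strictly exceeds every root for a proper induced subgraph ([14]; see [8, Chapter 6]). Thus, for real $\xi\ge\xi_*$, we have $\psi(B;\xi)>0$, except that $\psi(V(G);\xi_*)=0$.

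We use Harris's inequality [11], $\mathbb P(E\cap F)\ge\mathbb P(E)\mathbb P(F)$, and the van den Berg–Kesten inequality [4], $\mathbb P(E\circ F)\le\mathbb P(E)\mathbb P(F)$. Here $E$ and $F$ are increasing events and $\circ$ denotes disjoint occurrence. The next lemma is the standard splitting argument behind the second inequality.

**Lemma 4.** *Let $\mathcal Y$ be a finite family of finite sets of sites, and declare each $Y\in\mathcal Y$ open with probability $p^{|Y|}$, independently. Let $\mathcal G$ be a collection of subfamilies of $\mathcal Y$, each consisting of disjoint sets. The probability that some subfamily in $\mathcal G$ has all its members contained in $A$ is at most the probability that some subfamily in $\mathcal G$ has all its members open.*

*Proof.* Replace the state of a site $v$ by independent copies, one for each $Y\ni v$, and condition on all other variables. Each subfamily uses at most one copy. So either $v$ is irrelevant both before and after the change, or the event had conditional probability $p$ and now has conditional probability at least $p$. Repeat for every site. □

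## 3. The growth of a single box

The *corner* is the graph $\mathbb Z^k\times\mathbb N^\ell$ in which $(x,y)$ has infection threshold $2+|\{j:y_j>1\}|$. It is a one-sided version of the structures of [3]. Its *floor* is the set $\mathbb Z^k\times\{\mathbf 1\}$ of sites of threshold $2$, and we identify boxes in $\mathbb Z^k$ with their copies in the floor. Let $M$ be a large constant, to be chosen in Section 5.

**Definition.** Every singleton is a *clump*, and so is the union of two disjoint clumps whose bounding boxes are at distance at most $2$. A clump $Y$ is *small* if $|Y|<M$, and is a *seed* if $M\le|Y|<2M$. Let $\Pi(Y)$ be the projection to $\mathbb Z^k$ of its bounding box.

A small clump $Y$ is *attached* to a box $R$ if $\Pi(Y)\not\subset R$ and the bounding box of $Y$ is within distance $1$ of the floor and within distance $2$ of $R$. To *absorb* $Y$ is to replace $R$ by the smallest box $R+Y$ containing $R\cup\Pi(Y)$. We say that $Y$ *advances* the faces that move.

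By induction, the sides of the bounding box of a clump $Y$, each reduced by one, sum to at most $2(|Y|-1)$. Therefore
$$\phi(\Pi(Y))\le k+2(|Y|-1)\qquad\text{and}\qquad\phi(R+Y)\le\phi(R)+2|Y|.\tag{3}$$
Note also that a clump attached to $R$ is attached to every box $R'\supset R$ that does not contain $\Pi(Y)$.

The attached singletons that advance only the face $i$ form $a+1$ rows of $P_i$ sites each.

- There are $a$ *near rows* over the layer adjacent to the face: one in the floor, and $\ell$ adjacent to that one.
- There is one *far row*, in the floor at distance $2$ from the face.

These rows form the $L$-shaped set of [3]. The remaining attached singletons are the *edge sites*, floor sites that advance two adjacent faces by one layer each. If $R$ is infected and an attached singleton $Y$ lies in $A$, then $R+Y$ becomes infected.

### 3.1. The exploration

Declare each small clump $Y$ open with probability $p^{|Y|}$, independently. Fix a box $R^*$, and ignore all clumps with $\Pi(Y)\not\subset R^*$.

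A *state* is a box $R\subset R^*$ together with a set $B$ of *blocked* faces. Let $\mathcal N(R,B)$ be the set of attached clumps that advance only faces in $B$. In the state $(R,B)$ we know that these clumps are closed, and we know nothing else. A face is *frozen* if it lies in the corresponding face of $R^*$. In this section we assume that the frozen faces belong to $B$, and that every other face is at distance at least $4$ from the corresponding face of $R^*$.

There are two operations. Both skip clumps that are known to be closed.

- To *push* a face $i\notin B$, examine its near rows, and advance it by one layer if they contain an open site. Otherwise examine its far row, and advance it by two layers if that contains an open site. Otherwise the push *fails*, and $i$ is added to $B$.
- To *sweep*, examine the clumps of $\mathcal N(R,B)$ one at a time until an open one is found. If there is one, absorb it and remove from $B$ the faces that it advances.

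A *fine round*, starting from a state with $B\ne V(G)$, has four steps.

1. Push an arbitrary face $i\notin B$.
2. Sweep.
3. If Step 2 absorbed a singleton, push each face that it advanced by exactly one layer.
4. Sweep repeatedly, until a sweep finds nothing.

Call the new state $(R',B')$. We then forget everything except that the clumps of $\mathcal N(R',B')$ are closed. A forgotten clump receives a new independent coin if it is examined again. Each round enlarges $R$ or $B$, and adds $O(1)$ layers.

Fine rounds will be used when $R$ is nearly a cube of size about $L$. For other boxes we need a cruder version. Put
$$h(\phi)=\max\{\phi,L^{1/6}\sqrt\phi\},\qquad v(\phi)=\varepsilon_0\,q\,h(\phi)^{k-1},\qquad c_i(x)=g\big(\max\{qP_i(x),v(\phi(x))\}\big).$$
We call $c_i(x)$ the *price* of adding a layer at the face $i$. It is positive and nonincreasing in each coordinate of $x$. Writing $\Xi=1+\phi/L$, Proposition 3(b) gives
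$$c_i\le g(v(\phi))\le\tfrac5{12}\log(1/p)+O(1)\qquad\text{and}\qquad pe^{2g(v(\phi))}=O(\phi^{1-k}\Xi^{k-1}).\tag{4}$$

A *coarse round* differs from a fine one in two ways. Step 3 is omitted. In Step 1, each row is padded with an independent dummy site, so that it contains an open site with probability $1-\exp(-\max\{qP_i,v(\phi)\})$.

A round is *plain* if its first push succeeds and no sweep finds anything.

### 3.2. Estimates for one round

Put $w=\phi^{1/2}\,\Xi$ and $\sigma_0=\phi^{-1/2}\,\Xi^{kM+1}$.

**Lemma 5.** *Consider a coarse round starting from $(R,B)$ with $\phi=\phi(R)\le3kL\log L$. Let $\Lambda$ be the total price of the layers added, taken one at a time. Then*
$$\mathbb E[e^\Lambda;\text{ plain}]\le1\qquad\text{and}\qquad\mathbb E\big[e^\Lambda\sigma_0^{|B'|-|B|};\text{ not plain}\big]=O(1/w).$$

*Proof.* Call the contribution of a set of outcomes to $\mathbb E[e^\Lambda\sigma_0^{|B'|-|B|}]$ its *weight*. A successful first push has weight at most $\pi_1+\pi_2=1$. A failed push with nothing absorbed has weight at most $e^{-v(\phi)}\sigma_0=O(1/w)$.

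Now let $Y$ be a clump that is examined in a sweep and advances $b$ faces. There are two cases.

- The sweep directly follows a failed push of $i$. Then $Y$ advances $i$, since otherwise it was known to be closed. Put $e=b$.
- In any other sweep, $B$ is a subset of its initial value and the faces in $B$ have not moved. Then $Y$ is within distance $O(1)$ of a face that has moved, since otherwise it belongs to the initial set $\mathcal N(R,B)$. Put $e=b+1$.

In both cases $Y$ is within distance $O(1)$ of $e$ distinct faces, and absorbing it contributes a factor $\sigma_0^{1-e}$. (In the first case this includes the factor $\sigma_0$ from the failed push.) By (3) and (4), the probability of absorbing $Y$, multiplied by the exponential of its price, is $O(\Xi^{kM}\phi^{(1-k)|Y|})$.

Suppose that $Y$ is a singleton. In the first case it is an edge site. In the second it lies outside the initial box in some direction in which it advances no face. So $e\ge2$, and the $e$ faces can be taken in different directions. There are $O(\phi^{k-e})$ such singletons, and their total weight is $O(\Xi^{kM}(\phi\sigma_0)^{1-e})=O(1/w)$.

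There are $O(\phi^{k-\lceil e/2\rceil})$ choices of $Y$ with $|Y|\ge2$. As $k\ge2$, their total weight is $O(\Xi^{kM}\phi^{-\lceil e/2\rceil}\sigma_0^{1-e})$. For $e\ge2$ this is $O(1/w)$ by the choice of $\sigma_0$. For $e=1$ it is $O(1/w)$ because $\Xi^{kM+1}=O(\sqrt\phi)$.

Each successful sweep thus contributes a factor $O(1/w)$. There are at most $2k$ of them, since each removes a face from $B$. □

Call a fine round *typical* if one of the following happens, and nothing further is absorbed.

(i) The round is plain.

(ii) The first push fails.

(iii) The first push succeeds, Step 2 absorbs a singleton that advances a single face $j$, and the push in Step 3, if there is one, succeeds.

(iv) The first push fails, Step 2 absorbs an edge site of $i$ and some face $j$, and both pushes in Step 3 succeed.

In a typical round, every singleton that has been examined ends up either over $R'$ or in $\mathcal N(R',B')$. So, while the rounds are typical, no singleton needs a second coin.

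**Lemma 6.** *Fix $\eta\in(0,1)$, a vector $\xi\in\mathbb R^{V(G)}$ and a function $\psi$ on the subsets of $V(G)$. Let $z\in[\eta,1/\eta]$, evaluate $s$ and $\nu$ at $u=z^{k-1}$, and put*
$$\sigma=\sigma(z)=\nu\,\zeta(z)\,s^{-a-1}L^{-1/2}.$$
*Consider a fine round starting from $(R,B)$, where every side of $R$ is $zL+O(L^{9/10})$. Compute $\Lambda$ by charging $g(qP_j)-\xi_j\zeta(z)L^{-1/2}+o(L^{-1/2})$ for each layer added at a face $j$, where $P_j$ refers to the current box. Then the typical outcomes contribute*
$$\psi(B)+\frac{\nu\zeta(z)}{\sqrt L}\Big(\psi(B\cup i)+\sum_j\psi(B\setminus j)-\xi_i\psi(B)\Big)+o(L^{-1/2})$$
*to $\mathbb E[e^\Lambda\sigma^{|B'|-|B|}\psi(B')]$, where $j$ runs over the unfrozen faces in $B$ adjacent to $i$. The other outcomes contribute $O(1/L)$. The errors are uniform in $z$, and the same holds if only singletons are used.*

*Proof.* Define weights as before, with $\sigma$ in place of $\sigma_0$. Now $\sigma\asymp L^{-1/2}$, each layer costs $O(1)$, and there are $O(L^{k-e})$ small clumps close to the floor and to $e$ given faces. So, in the notation of the previous proof, singletons have total weight $O(L^{(1-e)/2})$ in a sweep, and larger clumps have total weight $O(L^{-(e+1)/2})$.

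It follows that a successful Step 2 contributes a factor $O(L^{-1/2})$, and only $O(1/L)$ unless it absorbs a singleton with $e=2$. Step 3 has weight $O(1)$. If no push in it fails, any further absorption contributes another factor $O(L^{-1/2})$. If one fails, we gain a factor $\sigma$, and each later sweep has weight $O(1)$: the unexamined singletons number $O(L^{k-2})$ and advance at most two faces, and the larger clumps that advance $b$ faces have weight $O(L^{k-b}p^2\sigma^{-b})=O(1)$. Hence the atypical outcomes have weight $O(1/L)$.

We turn to the typical outcomes. In them, each sweep finds nothing with probability $1-O(1/L)$. We evaluate all functions at $u$, which differs from each $qP_j$ by $o(1)$.

The identity $\pi_1+\pi_2=1$ holds exactly at $qP_i$. So (i) has weight $1-\nu\xi_i\zeta L^{-1/2}+o(L^{-1/2})$. Outcome (ii) has weight $(1+o(1))s^{a+1}\sigma=(1+o(1))\nu\zeta L^{-1/2}$.

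Fix an unfrozen face $j\in B$ adjacent to $i$. Each layer added at $i$ extends each row of $j$ by a set of unexamined sites. This set contains an open site with probability $(1+o(1))\kappa$, where $\kappa=z^{k-2}/L$. The same probability applies to the edge sites of $i$ and $j$.

Suppose that a blocked face is advanced by exactly one layer. Its new near row in the floor is then known to be closed, apart from $O(L^{k-2})$ sites, while its other $a-1$ near rows and its far row are unexamined. So a successful push of this face in Step 3 has weight $\omega+o(1)$.

Up to factors $1+o(1)$, outcomes (iii) and (iv) for the face $j$ therefore have weights
$$(\pi_1+2\pi_2)\,\frac\kappa\sigma\Big(\frac{a\omega}\beta+\frac1{\beta^2}\Big)\qquad\text{and}\qquad s^{a+1}\,\frac\kappa\sigma\cdot\frac{\omega^2}{\beta^2}.$$
Both end with $B'=B\setminus j$. By (1) their sum is $\nu^2\zeta^2/(Ls^{a+1}\sigma)=\nu\zeta L^{-1/2}$. □

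## 4. The upper bound

Let $0\le j\le\ell+1$, and let $A$ be a $p$-random subset of $\mathbb Z^{d-j}\times\mathbb N^j$. Take a box $Q\subset\mathbb Z^{d-j}$, and repeatedly infect those sites of $Q\times\{\mathbf 1\}$ that have at least $r-j$ infected neighbors. Say that $Q$ is *filled at level $j$* if all of $Q\times\{\mathbf 1\}$ becomes infected. This event depends only on sites within distance $1$ of $Q\times\{\mathbf 1\}$. Let $f_j(t)$ be its probability for a cube of side $t$. Level $\ell$ is the floor of the corner.

**Proposition 7.** *For every $\varepsilon>0$, if $p$ is small and $t\ge L^2$, then*
$$f_\ell(t)\ge\exp\big(-k\lambda L+(k\mu-\varepsilon)\sqrt L\big).$$

*Proof.* Write $S\Rightarrow R$ for the event that $R$ is filled once $S\subset R$ is infected. These events are increasing, so by Harris's inequality we may multiply their probabilities along a chain of boxes.

Since $\pi_1+\pi_2=1$, repeated pushes advance a face $i$ by at least $m$ layers with probability at least $\exp(-(m+1)g(qP_i))$. We call this *straight growth*. Fix small constants $\eta,\gamma>0$.

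**Claim.** *If $S$ is a cube of side $zL$ with $z\in[\eta,1/\eta]$, then there is a cube $S'\supset S$ of side $z'L$, with $(z'-z)L\asymp L^{3/5}$, such that*
$$\log\mathbb P(S\Rightarrow S')\ge-kL\int_z^{z'}g(y^{k-1})\,dy+(1-O(\sqrt\gamma))\,k\xi_*\zeta(z)(z'-z)\sqrt L .$$

*Proof.* Run fine rounds from $(S,\varnothing)$, using only singletons, with $R^*$ very large. Abort if a round is atypical or all faces become blocked. Otherwise stop once $\phi$ has increased by at least $L^{3/5}$. Let $\mathcal P(R)$ be the probability of stopping at $R$. No singleton needs a second coin, so $\mathcal P(R)\le\mathbb P(S\Rightarrow R)$.

Put $u=z^{k-1}$ and
$$\Phi=(g(u)+u|g'(u)|)\,\phi-q|g'(u)|\,V.$$
A layer at the face $j$ increases $\Phi$ by $g(u)+g'(u)(qP_j-u)$. For the boxes that occur here, this equals $g(qP_j)+O(L^{-4/5})$. Given vectors $\xi,\xi'$ with $\xi_j=\xi_{-j}$, and writing $x=\dim R$, set
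$$Z=\exp\Big(\Phi(R)-\zeta(z)L^{-1/2}\sum_{j=1}^k\xi_jx_j\Big)\,\sigma^{|B|}\,\psi(B;\xi'),$$
with $Z=0$ after an abort.

First take $\xi'=\xi_*$ and $\xi=\xi_*-\gamma$. By (2), the bracket in Lemma 6 equals $\gamma\psi(B;\xi_*)>0$. Also $\psi(V(G);\xi_*)=0$, so nothing is lost by aborting when all faces are blocked. Thus $Z$ is a submartingale. There are only $L^{O(1)}$ final boxes, so for one of them, say $R$,
$$\log\mathcal P(R)\ge\Phi(S)-\Phi(R)+(\xi_*-\gamma)\zeta(z)L^{-1/2}|y|-O(\log L),\tag{5}$$
where $y=\dim R-\dim S$ and $|y|=\sum_j y_j=L^{3/5}+O(1)$.

Next we show that this $R$ is nearly a cube. Fix distinct $j,j'\in[k]$. Obtain $\xi'$ from the constant vector $\xi_*+C\gamma$ by subtracting $\sqrt\gamma$ at $\pm j$ and adding $\sqrt\gamma$ at $\pm j'$. At $\xi_*$, the partial derivatives of $\psi(V(G);\cdot)$ are the numbers $\psi(V(G)\setminus i;\xi_*)$, which are positive and equal. So, if $C=C(k)$ is large and $\gamma$ is small, then $\psi(B;\xi')>0$ for every $B$. With $\xi=\xi'+\gamma$, the bracket in Lemma 6 is negative and $Z$ is a supermartingale. Hence
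$$\log\mathcal P(R)\le\Phi(S)-\Phi(R)+\zeta(z)L^{-1/2}\big((\xi_*+(C+1)\gamma)|y|+\sqrt\gamma\,(y_{j'}-y_j)\big)+O(\log L).$$
Comparing this with (5) gives $y_j-y_{j'}\le O(\sqrt\gamma)|y|$.

Let $S'$ be a smallest cube containing $R$. Then $k(z'-z)L=(1+O(\sqrt\gamma))|y|$. Straight growth gives $\log\mathbb P(R\Rightarrow S')\ge\Phi(R)-\Phi(S')-O(1)$. Finally, $\Phi(S')-\Phi(S)\le kL\int_z^{z'}g(y^{k-1})\,dy$ because $g$ is convex. Together with (5), these prove the claim. □

Start from an infected site at the center of $[t]^k$, and grow through nested cubes until $[t]^k$ is filled. Use the claim while the side is between $\eta L$ and $L/\eta$. Outside this range, use straight growth to pass from side $m$ to side $m'=m+\lceil\sqrt m\,\rceil$, shortening the last step if necessary.

Such a step has probability at least $\exp(-k(m'-m+2)g(u))$, where $u=qm^{k-1}$. The quantity $k(m'-m+2)g(u)$ exceeds $k\int_m^{m'}g(qy^{k-1})\,dy$ by $O(\alpha(u))$, where $\alpha(u)=g(u)+u|g'(u)|$. These excesses sum to at most
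$$O(\log L)+C\sqrt L\int_{z\notin[\eta,1/\eta]}\alpha(z^{k-1})\,z^{-1/2}\,dz,$$
with $C$ independent of $\eta$. The integral tends to $0$ with $\eta$. The proposition follows on taking $\eta$ and $\gamma$ small. □

We pass from level $\ell$ to level $0$ by the usual induction on the dimension [3, 16, 17].

*Proof of Theorem 2 when $\mu'<\mu$.* Fix $0<\varepsilon<\mu-\mu'$, and put
$$T_{\ell+1}=p^{-2},\qquad \log T_\ell=\lambda L-(\mu-\varepsilon)\sqrt L,\qquad\log T_j=T_{j+1}(\log T_{j+1})^5\quad(j<\ell).$$
We prove the following by downward induction on $j$.

(a) For $j\le\ell$ and all $t$, we have $f_j(t)\ge\exp(-(\log T_j)^4)$. If $j<\ell$, then $f_j(t)\ge T_j^{-1/2}$.

(b) For $j\le\ell+1$ and each fixed $b$, if $p$ is small then $f_j(t)\ge1-\exp(-(\log t)^b)$ for all $t\ge T_j$.

At level $\ell+1$ the threshold is $1$, so $f_{\ell+1}(t)\ge1-e^{-qt}$ and (b) holds. At level $\ell$, (a) follows from Proposition 7 if $t\ge L^2$. For smaller $t$ it follows from $f_\ell(t)\ge p^{kt}$, since a cube is filled by its $k$ edges at a vertex.

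Suppose that a box with all sides in $\{m,m+1\}$ is infected at level $j$. An adjacent layer is covered by at most $2^d$ cubes of side $m$ and of one dimension less. The layer becomes infected if each of these is filled at level $j+1$, the next layer outwards supplying the additional coordinate. By Harris's inequality, for $j<\ell$,
$$f_j(t)\ge p\prod_{m<t}f_{j+1}(m)^{d2^d}\ge\exp\big(-O(T_{j+1}(\log T_{j+1})^4)\big).$$
This proves (a).

For (b), let $t\ge T_j$ and $m=\lceil\exp((\log t)^{1/3})\rceil$, so that $m\ge\max\{T_{j+1},L^2\}$. The cube of side $t$ contains at least $(t/4m)^{d-j}$ cubes of side $m$ that are filled independently. The expected number of filled ones is at least $m$. For $j<\ell$ this follows from (a), and for $j=\ell$ from the bound $f_\ell(m)\ge T_\ell^{-k}e^{\varepsilon\sqrt L}$ of Proposition 7. So one of them is filled, except with probability $e^{-m}$.

A filled cube grows to the whole cube unless one of $O(t^{d+1})$ cubes of codimension one and side at least $m$ is not filled at level $j+1$. By (b) at level $j+1$, with exponent $3b+6$, this has probability $O(t^{d+1})\exp(-(\log t)^{b+2})$. This proves (b).

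Now $\log_{(r-1)}T_0=\log T_\ell+O(\log L)$, so $n-2\ge T_0$. Thus $[2,n-1]^d$ is infected with high probability. We add the $2d$ outer layers one at a time. Each is covered by at most $2^d$ copies of $[n-2]^{d-1}$, and it suffices that the $(r-1)$-neighbor process percolates in each copy. For $r=2$ this clearly has probability tending to $1$. For $r\ge3$, Theorem 5 of [3] says that it does so whenever $p\ge((\lambda(d-1,r-1)+1)/\log_{(r-2)}(n-2))^{d-r+1}$, and our $p$ is far larger. □

## 5. Percolation in a corner

In this section $A$ is a $p$-random subset of the part $[2t]^k\times[2t]^\ell$ of the corner, where $t=\lceil L^4\rceil$.

**Definition.** *Droplets* are boxes in $\mathbb Z^k$, each with a *witness set* contained in $A$, generated by the following rules.

(D1) If $Y\subset A$ is a seed, then $\Pi(Y)$ is a droplet with witness set $Y$.

(D2) If $R$ is a droplet with witness set $W$, and a small clump $Y\subset A\setminus W$ is attached to $R$, then $R+Y$ is a droplet with witness set $W\cup Y$.

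(D3) If two droplets with disjoint witness sets are at distance at most $2$, then the smallest box containing both is a droplet. Its witness set is the union of theirs.

The aim of this section is the following bound.

**Theorem 8.** *There is a constant $M\ge 18d$ such that, for every $\varepsilon>0$ and all small $p$, the probability that some droplet has $\phi\ge kL\log L$ is at most $\exp(-k\lambda L+(k\mu+\varepsilon)\sqrt L)$.*

Droplets control the infection through a variant of the rectangles process of [1, 15].

**Lemma 9.** *There are droplets with disjoint witness sets, and small clumps whose bounding boxes are pairwise at distance at least $3$, such that $[A]$ lies in the union of these bounding boxes and the cylinders $R\times\mathbb N^\ell$ over these droplets.*

*Proof.* Start with the singletons of $A$, and apply the following operations while possible.

- Merge two small clumps whose bounding boxes are within distance $2$. If the result is a seed, turn it into a droplet.
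- Let a droplet absorb a small clump attached to it.
- Merge two droplets within distance $2$.

Each operation reduces the number of objects. At the end, the union in the statement contains $A$. A site outside this union has at most one neighbor in the cylinders and at most one in the bounding boxes. It could therefore be infected only if it lay in the floor and had two distinct such neighbors. But then a clump would be attached to a droplet. □

### 5.1. A potential

We choose constants in the order $M$, $K$ (large), $\eta$ (small), $K'$ (large). For $x\in\mathbb N^k$ put $z=\phi(x)/(kL)$. Say that $x$ is in the *middle range* if $z\in[\eta,1/\eta]$. Call it *central* if, in addition, $|x_j-zL|\le L^{9/10}$ for all $j$. Define
$$\theta(x)=\begin{cases}(\xi_*+\eta)\,\zeta(z)\,L^{-1/2}&\text{if $x$ is central},\\ K'L^{-1/2}&\text{if $x$ is in the middle range but not central},\\ K/w(\phi(x))&\text{otherwise.}\end{cases}$$
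Let $F(x)$ be the minimum, over increasing lattice paths from $\mathbf 1$ to $x$, of the sum of $c_j(y)-\theta(y)$ over the steps $y\to y+e_j$. This is a corrected form of Holroyd's variational functional [15].

**Lemma 10.** *Given $K$ and $\varepsilon>0$, if $\eta$ is small enough and $\phi(x)\ge kL\log L$, then $F(x)\ge k\lambda L-(k\mu+\varepsilon)\sqrt L$.*

*Proof.* Fix a path, and let $V_m$ be the value of $V$ at its point with $\phi=m$. Put
$$U_m=(m/k)^k,\qquad\Delta_m=U_m-V_m\ge0,\qquad u_m=q(U_{m+1}-U_m),\qquad\gamma_m=|g'(u_m)|.$$
Let $m_0=\lceil L^{1/3}\rceil$. For $m\ge m_0$ we have $v(m)\le\varepsilon_0k^{k-1}u_m$. The step from $m$ to $m+1$ has $P_j=V_{m+1}-V_m$. By convexity and Proposition 3(c), its price is at least
$$g(u_m)+\gamma_m(u_m-qP_j)=g(u_m)+q\gamma_m(\Delta_{m+1}-\Delta_m).$$
Summing by parts, the total price of the path is at least
$$\sum_{m_0\le m<\phi(x)}g(u_m)-q\gamma_{m_0}\Delta_{m_0}+\sum_{m_0<m<\phi(x)}q(\gamma_{m-1}-\gamma_m)\Delta_m .$$
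Since $u_m\le q((m+1)/k)^{k-1}$, Proposition 3(b) shows that the first two terms together are at least $k\lambda L-O(L^{1/3}\log L)$.

Every term of the last sum is nonnegative. In the middle range $\gamma_{m-1}-\gamma_m=\Omega(1/L)$, because $g''>0$. At a noncentral point of that range, stability of the AM–GM inequality gives $\Delta_m=\Omega(L^{k-1/5})$. The corresponding term is then $\Omega(L^{-1/5})$, which exceeds $\theta=K'L^{-1/2}$.

The values of $\theta$ at central points sum to at most $(\xi_*+\eta)k\sqrt L\,(\int_0^\infty\zeta+o(1))$. Those outside the middle range sum to at most $CK\sqrt{\eta L}$, with $C=C(k)$. The lemma follows. □

**Lemma 11.** *If $\phi(y)\le\phi(x)$ and $\max\{x,y\}\le x'\le x+y+\mathbf 1$ coordinatewise, then*
$$F(x')\le F(x)+F(y)+k\log(1/p).$$

*Proof.* Put $m=\min\{\phi(y),L\}$, and take an optimal path for $F(y)$. The values of $\theta$ along it sum to $O(\sqrt m)$, so its price is at most $F(y)+O(\sqrt m)$.

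Map each point $b$ of this path to $b'=\min\{x+b-\mathbf 1,x'\}$. The image is a path from $x$, possibly with pauses. Since $b'\ge b$, no step becomes more expensive.

Moreover $b'\ge x$, so each new step has price at most $g(\varepsilon_0u)$, where $u=qh(m)^{k-1}\le1$. If $\phi(b)\le\delta m$, then $h(\phi(b))\le\sqrt\delta\,h(m)$, and the old step has price at least $g(\sqrt\delta\,u)$. By Proposition 3(b), this exceeds $g(\varepsilon_0u)+1$ for a small constant $\delta>0$. So we save at least $\delta m-k$, which is at least the error $O(\sqrt m)$ minus a constant.

The image path can be extended to $x'$ in at most $2k$ steps. By (4), these cost at most $\frac56k\log(1/p)+O(1)$. As $\theta\ge0$, the lemma follows. □

### 5.2. Growth without merging

Write $S\to R$ for the event that $R$ can be obtained from $S$ by successively absorbing disjoint attached small clumps contained in $A$.

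**Lemma 12.** *There is $C_0$, depending only on $k$, with the following property. Suppose that $K=K(M)$ and $K'=K'(M,\eta)$ are large and that $p$ is small. Then, for all boxes $S\subset R$ with $\phi(R)\le3kL\log L$,*
$$\mathbb P(S\to R)\le p^{-C_0}e^{F(S)-F(R)}.$$

*Proof.* By Lemma 4 we may suppose that the small clumps are open independently. Explore from $(S,\varnothing)$ with $R^*=R$, and call the current box $Q$. Use fine rounds when $\dim Q$ is central and coarse rounds otherwise.

If, before a round, a face not yet declared frozen is within distance $3$ of the corresponding face of $R$, we *restart*. That is, we move this face to the boundary of $R$, declare it frozen, reset $B$ to the set of frozen faces, and forget what we know. There are at most $2k$ restarts. Stop when $B=V(G)$.

At the end, every clump attached to $Q$ has been examined. Every clump ever found open, on its first coin or a later one, lies over $Q$. So if $S\to R$ holds, induction along the absorbing sequence shows that all its boxes lie in $Q$, and hence $Q=R$.

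Let $Z=e^{F(Q)}\Psi$, where
$$\Psi=\begin{cases}\sigma(z)^{|B|}\,\psi(B;\xi_*+\eta/2)&\text{in the middle range},\\ \sigma_0(\phi)^{|B|}&\text{otherwise.}\end{cases}$$
Then $p^{2k}\le\Psi=O(1)$. Adding a layer at the face $j$ increases $F$ by at most $c_j-\theta$.

Call a round *exceptional* if it starts with $\phi$ below a large constant, or within a large constant of an end of the middle range. There are $O(1)$ such rounds. By Lemmas 5 and 6, each multiplies the expectation of $Z$ by $O(1)$. We claim that the other rounds do not increase it.

In a fine round, each layer increases $F$ by at most $g(qP_j)-(\xi_*+\eta)\zeta(z)L^{-1/2}+o(L^{-1/2})$, provided $K'$ is large. Also $\sigma(z)$ changes by a factor $1+O(1/L)$. By (2), the bracket in Lemma 6 is at most $-(\eta/2)\psi(B;\xi_*+\eta/2)$, which proves the claim in this case.

In a coarse round, a plain outcome adds at least one layer and changes $\Psi$ by a factor $1+O(1/\phi)$. Any outcome changes $\Psi$ by a factor $O(\sigma_0^{|B'|-|B|})$. By Lemma 5, the expectation of $Z$ is multiplied by at most
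$$e^{-\theta}(1+C/\phi)+C/w .$$
Outside the middle range $C$ does not depend on $\eta$, so this is at most $1$ when $K=K(M)$ is large and the round is not exceptional. In the middle range it is at most $1$ when $K'$ is large.

Finally, by (4), each restart multiplies $Z$ by at most $p^{-2k-2}$. Optional stopping gives
$$\mathbb P(Q=R\text{ at the end})\,p^{2k}e^{F(R)}\le O(1)\,p^{-2k(2k+2)}e^{F(S)}.\qquad\square$$

### 5.3. Proof of Theorem 8

Put $C_1=C_0+10k+1$, and take an integer $M\ge6(C_0+C_1+3k+4\ell+1)$. This is legitimate because $C_0$ does not depend on $M$. Let $\mathcal D(R)$ be the increasing event that $R$ is a droplet. We prove by induction on $\phi(R)$ that
$$\mathbb P(\mathcal D(R))\le p^{C_1}e^{-F(R)}\qquad\text{whenever }\phi(R)\le3kL\log L.\tag{6}$$

Take a derivation of $R$ with a minimal witness set. Undo applications of (D2) until we reach a box $S$ produced by (D1) or (D3). The event $S\to R$ occurs disjointly from the event that produces $S$. There are at most $p^{-3k}$ boxes inside $R$.

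Suppose that $S$ comes from (D1). There are $O(t^\ell)=O(p^{-4\ell})$ seeds $Y$ with $\Pi(Y)=S$. By (3) and (4), each satisfies $e^{F(S)}=O(p^{-5|Y|/6})$. So the probability that one of them lies in $A$ is $O(p^{M/6-4\ell})e^{-F(S)}$.

Suppose that $S$ comes from merging $S_1$ and $S_2$. By minimality both are proper subsets of $S$, and $\mathcal D(S_1)\circ\mathcal D(S_2)$ holds. By the van den Berg–Kesten inequality, the induction hypothesis and Lemma 11, this has probability at most $p^{2C_1-k}e^{-F(S)}$.

Now sum over $S$, $S_1$ and $S_2$, and apply the van den Berg–Kesten inequality and Lemma 12. We obtain
$$\mathbb P(\mathcal D(R))\le p^{-3k-C_0}\big(O(p^{M/6-4\ell})+p^{2C_1-7k}\big)e^{-F(R)}=O(p^{C_1+1})\,e^{-F(R)},$$
which proves (6).

If some droplet has $\phi\ge kL\log L$, then the first such box in its derivation has $\phi\le3kL\log L$. There are $L^{O(1)}$ possible boxes. The theorem follows from (6) and Lemma 10, applied with $\varepsilon/2$. □

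## 6. Proof of Theorem 1

It remains to prove Theorem 2 when $\mu'>\mu$. We use the slicing method of Cerf, Cirillo and Manzo [5, 6]. Our slabs will be thicker than the critical droplets, so no count of paths is needed.

For $0\le j\le\ell$, give the cube $[2t]^d$ the $j$ *walls* $\{v_i=1\}$, $i\le j$. Let the threshold of a site be $r$ minus the number of walls containing it. Let $\varrho_j(t)$ be the probability that $[A]$ contains a connected set of diameter at least $t$. This increases with $j$, and the case $j=\ell$ is the structure of Section 5.

Consider a slab of this cube, perpendicular to $e_i$ and of thickness at least $2$. Keep the walls in the other directions, and make both $i$-faces of the slab walls. The closure in this new structure of the part of $A$ in the slab contains the part of $[A]$ in the slab. These closures are independent for disjoint slabs. If we cut the cube into slabs of thickness $b$, a connected set of extent at least $t$ in direction $i$ crosses at least $t/b-2$ consecutive slabs.

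**Lemma 13.** *Let $\varepsilon>0$ and $t=\lceil L^4\rceil$. Then $\varrho_j(t)\le e^{-L^2}$ for $j<\ell$, and*
$$\varrho_\ell(t)\le\exp\big(-k\lambda L+(k\mu+\varepsilon)\sqrt L\big).$$

*Proof.* The expected number of seeds in $A$ is $O(t^dp^M)\le1/e$. So, except with probability $e^{-L^2}$, the set $A$ does not contain $L^2$ disjoint seeds. Assume this, and let $X\subset[A]$ be connected with extent at least $t$ in direction $i$.

Suppose that $j<\ell$, or that $i\le j$. Cut the cube perpendicular to $e_i$ into slabs of thickness $4M$. Each slab has walls in at most $\ell$ directions, so all its thresholds are at least $2$. If a slab contains no seed, then merging clumps as in Lemma 9 covers its closure by boxes of diameter at most $2M$ at mutual distance at least $3$. Such a slab is not crossed. But $X$ crosses more than $L^2$ slabs, a contradiction.

So $j=\ell$ and $i>\ell$. Apply Lemma 9. Every witness set contains a seed, so there are fewer than $L^2$ droplets. The boxes of the small clumps are pairwise nonadjacent, so every site of $X$ is within distance $2M$ of a cylinder. If all droplets had $\phi<kL\log L$, the extent of $X$ in direction $i$ would be $O(L^3\log L)<t$. The lemma now follows from Theorem 8, applied with $\varepsilon/2$. □

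We also need a standard fact ([5]; see [3, Lemma 37]). *If a closure contains a connected set of diameter at least $t$, then there is a connected set $X\subset[A\cap X]$ of diameter between $t$ and $2t$.* To see this, infect the sites one at a time, and take the first component whose diameter reaches $t$.

**Lemma 14.** *There is a constant $C$ such that, if $0\le j<\ell$ and $T\ge6t$, then*
$$\varrho_j(T)\le2dT\,\Big(C\sum_{m=0}^{j+1}T^{d-m}\varrho_m(t)\Big)^{T/(3t)-2}.$$

*Proof.* Use slabs of thickness $3t$. There are at most $2dT$ choices for the direction and the first slab crossed. A crossed slab contains a set $X$ as above. This set meets at most one wall in each direction, and so meets $m\le j+1$ walls in all. It therefore lies in a cube of side $2t$ that has these $m$ walls among its faces. There are $O(T^{d-m})$ such cubes. Each contains such a set with probability at most $\varrho_m(t)$, as we see by extending $A$ randomly outside the slab. The slabs are independent, so the bound follows. □

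*Proof of Theorem 2 when $\mu'>\mu$.* Fix $0<\varepsilon<k(\mu'-\mu)$. Write $N_j=\log_{(j)}n$, so that $N_{\ell+1}=\lambda L-\mu'\sqrt L$. Put
$$t_\ell=\lceil L^4\rceil,\qquad t_j=\lceil N_{j+1}N_{j+2}^5\rceil\quad(0\le j<\ell),\qquad t_{-1}=n .$$
For $0\le j<\ell$ we have
$$\frac{t_j}{t_{j+1}\log t_{j-1}}\to\infty.\tag{7}$$

We show by downward induction on $j=\ell,\dots,0$ that
$$\sum_{m=0}^{j}t_{j-1}^{\,d-m}\varrho_m(t_j)\to0.\tag{8}$$
For $j=\ell$, note that $\log t_{\ell-1}=N_{\ell+1}+O(\log L)$ and $d-\ell=k$. By Lemma 13, the term $m=\ell$ is at most
$$\exp\big(-(k(\mu'-\mu)-\varepsilon)\sqrt L+O(\log L)\big),$$
and the other terms are at most $\exp(O(L)-L^2)$.

Now let $j<\ell$, and suppose that (8) holds for $j+1$. Lemma 14, with $T=t_j$ and $t=t_{j+1}$, gives $\varrho_j(t_j)\le2dt_j\exp(-t_j/(4t_{j+1}))$. By (7), this is at most $t_{j-1}^{-d-1}$. Since $\varrho_m\le\varrho_j$ for $m\le j$, we obtain (8) for $j$.

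If $A$ percolates in $[n]^d$, there is a connected set $X\subset[A\cap X]$ of diameter between $t_0$ and $2t_0$. This has probability at most $n^d\varrho_0(t_0)$, which tends to $0$ by (8). Theorem 2 is proved, and Theorem 1 follows. □
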